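\documentclass[12pt]{article}

\usepackage{amsmath,amssymb}
\usepackage[english]{babel}
\def\findemo{\hfill \rule{6pt}{6pt}}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\hX{\widehat{X}}
\def\hO{\widehat{O}}
\def\hU{\widehat{U}}
\def\hu{\widehat{u}}
\def\eps{\varepsilon}
\DeclareMathOperator{\spn}{span}

\begin{document}

\baselineskip=14pt
\frenchspacing

\newtheorem{thm}{Theorem}[section]
\newtheorem{theo}[thm]{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lema}[thm]{Lemma}
\newtheorem{rema}[thm]{Remark}
\newtheorem{fact}[thm]{Fact}

\title{The weak topology determines a Banach space\linebreak up to isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

All Banach spaces in this paper are real, and operators are linear and bounded. We write $X^*$ for the dual of $X$ and $B_X$ for its closed unit ball. For a subspace $F\subseteq X^*$, the symbol $\sigma(X,F)$ stands for the topology of pointwise convergence on $F$. The subspace is \emph{norming} if $\sup\{|f(x)|:f\in F\cap B_{X^*}\}$ defines an equivalent norm on $X$. The weak topology of a space and the weak$^*$ topology of a dual space are the two main examples, and in both of them $F$ is norm closed.\\

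Ferrari, Orihuela and Raja \cite{FOR} characterized the existence of $\sigma(X,F)$-lower semicontinuous norms that are rotund, or $\sigma(X,F)$-locally uniformly rotund, through generalized metric properties of unit spheres. Their work belongs to a programme which seeks to recognize isomorphic properties of a Banach space in its weak topologies. The criteria obtained there usually retain some extra structure: they refer to a suitable equivalent norm, or to slices as in \cite{OST}. Purely topological criteria are known in particular cases, such as Smith's theorem on dual rotund norms for Asplund spaces \cite{Smi}. Behind this programme lies a basic question. Which isomorphic properties of $X$ are determined by the topological space $(X,\sigma(X,F))$ alone?\\

The classification theorems for related topologies suggest that most of the information should be lost. Infinite-dimensional Banach spaces of the same density are norm homeomorphic, by the theorems of Kadec and Toru\'nczyk \cite{Kad,Tor}. By Keller's theorem, the weak unit balls of all separable infinite-dimensional reflexive spaces are homeomorphic to the Hilbert cube. Banakh \cite{Ban} classified the weak topologies of spaces with separable dual up to \emph{sequential} homeomorphism, and in that sense all the spaces $\ell_p$, $1<p<\infty$, are equivalent. Rigidity has been studied for \emph{uniform} homeomorphisms of boundedly compact spaces, see Mankiewicz and Vil\'{\i}movsk\'y \cite{MV}. For arbitrary homeomorphisms we are not aware of any earlier result that distinguishes $\ell_2$ from $\ell_3$ in their weak topologies.\\

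Our main result says that no information is lost.

\begin{theo}\label{main}
Let $X$ and $Y$ be Banach spaces and let $F\subseteq X^*$ and $G\subseteq Y^*$ be norm closed norming subspaces. The following statements are equivalent:
\begin{itemize}
\item[(i)] the topological spaces $(X,\sigma(X,F))$ and $(Y,\sigma(Y,G))$ are homeomorphic;
\item[(ii)] there is an isomorphism $T$ of $X$ onto $Y$ such that $T^*(G)=F$.
\end{itemize}
\end{theo}

No separability, boundedness or uniform continuity is assumed. The closedness of the norming subspaces cannot be omitted. Indeed, $C([0,\omega])$ and $C([0,\omega^\omega])$ are homeomorphic in their pointwise topologies \cite{DGM}, but they are not isomorphic \cite{BP}. The two main examples give the following statement.

\begin{coro}\label{weak}
For Banach spaces $X$ and $Y$ the following statements are equivalent:
\begin{itemize}
\item[(i)] $X$ and $Y$ are isomorphic;
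\item[(ii)] $(X,w)$ and $(Y,w)$ are homeomorphic;
\item[(iii)] $(X^*,w^*)$ and $(Y^*,w^*)$ are homeomorphic.
\end{itemize}
\end{coro}

Even a single dimension is detected. If $X$ is Gowers' space which is not isomorphic to its hyperplanes \cite{Gow}, then $(X,w)$ is not homeomorphic to $(X,w)\times\R$. As for the question above, every isomorphic property of the pair $(X,F)$ turns out to be a topological property. We record this for the renormings considered in \cite{FOR}.

\begin{coro}\label{renorm}
Let $F$ be a norm closed norming subspace of $X^*$. Whether $X$ has an equivalent $\sigma(X,F)$-lower semicontinuous norm which is rotund (respectively, $\sigma(X,F)$-locally uniformly rotund, or locally uniformly rotund) depends only on the homeomorphism type of $(X,\sigma(X,F))$.
\end{coro}

Our method also applies to the spaces $C_p(\Omega)$ of continuous real functions on a Tychonoff space $\Omega$ with the pointwise topology. Krupski and Marciszewski \cite{Kru,KM} asked whether $C_p(K)$ can be homeomorphic to $(C(L),w)$ for infinite compact spaces $K$ and $L$, and excluded this for several classes of compacta. K\c{a}kol, Leiderman and Michalak \cite{KLM} considered the same problem for arbitrary $\Omega$ and arbitrary Banach spaces, and found necessary conditions. The answer is always negative.

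\begin{theo}\label{cp}
Let $\Omega$ be a Tychonoff space, $Y$ a Banach space and $G\subseteq Y^*$ a norm closed norming subspace. Every continuous map from $C_p(\Omega)$ into $(Y,\sigma(Y,G))$ is norm bounded on some neighbourhood of each point. Consequently, if $Y$ is infinite-dimensional, no such map is open, and the two spaces are not homeomorphic.
\end{theo}

The second section shows that a continuous map between weak topologies is locally, up to a bounded error, a combination of finitely many operators. Theorem \ref{cp} is proved at the end of that section. In the third section we apply this to a homeomorphism and its inverse. We obtain a Fredholm operator, and the Brouwer degree shows that its index is zero.

\section{A local linearisation principle}

An operator $T:X\to Y$ will be called \emph{$\sigma$-continuous} if it is continuous from $\sigma(X,F)$ to $\sigma(Y,G)$, that is, if $T^*(G)\subseteq F$.

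\begin{theo}\label{local}
Let $F\subseteq X^*$ and $G\subseteq Y^*$ be norm closed norming subspaces and let $h:(X,\sigma(X,F))\to(Y,\sigma(Y,G))$ be continuous. Every point of $X$ has a $\sigma(X,F)$-open neighbourhood $U$ for which there are $\sigma$-continuous operators $T_1,\dots,T_s:X\to Y$ and bounded functions $c_1,\dots,c_s:U\to\R$ such that
$$ \sup_{x\in U}\Big\|h(x)-\sum_{j=1}^s c_j(x)T_jx\Big\|<\infty. $$
Moreover, for every $\eps>0$, each nonempty $\sigma(X,F)$-open subset of $U$ contains another one on which all the $c_j$ have oscillation at most $\eps$.
\end{theo}

\begin{rema}
The map $x\mapsto(2+\sin f(x))x$, with $0\neq f\in X^*$ and $X$ infinite-dimensional, shows that the coefficients cannot be taken constant. The weakly continuous map $(x_n)\mapsto(\sin x_n)$ on $c_0$ shows that the error need not be compact.
\end{rema}

The proof starts from an idea which is familiar in $C_p$-theory, in the work of Gul'ko, Marciszewski and Okunev (see \cite{vM}): continuity yields finite supports, and Baire's theorem bounds their size. Linearity will then come from a Pexider type equation for three functions whose supports are in general position.

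By translation it is enough to work at the origin. Until the proof of Theorem \ref{local} we do not assume that $F$ is closed. We fix $h$ and put
$$ u_g=g\circ h \qquad (g\in G). $$
Thus $u_g$ is $\sigma(X,F)$-continuous, and $g\mapsto u_g(x)$ is linear and bounded for each $x$. For a finite set or tuple $\Phi$ in $X^*$ we call
$$ O(\Phi)=\{x\in X:|f(x)|<1 \mbox{ for all } f\in\Phi\} $$
a \emph{tube}. The first lemma uses the standard argument for minimal usco maps.

\begin{lema}\label{tubes}
There are $n\in\N$ and a tube $O$ with the following property. For every finite $A\subseteq O$ there is $\eta(A)>0$ such that each $g\in G$ with $\|g\|<\eta(A)$ admits a set $\Phi\subseteq X^*$ of at most $n$ elements with $A\subseteq O(\Phi)$ and $|u_g|\leq n$ on $O(\Phi)$.
\end{lema}

\noindent
{\bf Proof.} The sets
$$ R_m=\{(g,\Phi)\in G\times(mB_{X^*})^m: |u_g|\leq m \mbox{ on } O(\Phi)\} $$
are closed for the product of the norm and weak$^*$ topologies. Since the second factor is compact, their projections to $G$ are closed. These projections cover $G$, so one of them, say that of $R_m$, contains a closed ball $B$ of positive radius. By Zorn's lemma and the compactness of the fibres, there is a minimal closed set $R\subseteq R_m$ whose projection is $B$. Pick $(g^*,\Phi^*)\in R$ and put $O=O(\Phi^*)$.

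If $A\subseteq O$ is finite, then $\{(g,\Phi)\in R:A\not\subseteq O(\Phi)\}$ is a proper closed subset of $R$. Its projection is a proper closed subset of $B$, so it misses an open ball contained in $B$, with centre $g_1$ and radius $\eta(A)$, say. For $\|g\|<\eta(A)$ write $g=(g_1+g)-g_1$ and join the tuples which $R$ assigns to $g_1+g$ and $g_1$. The lemma follows with $n=2m$.\findemo\\

We keep $n$ and $O$ fixed. Let $\hX$ be the space of all linear functionals on $X^*$, bounded or not, with the topology of pointwise convergence. A Hamel basis of $X^*$ identifies $\hX$ with a power of $\R$. Hence $\hX$ is a Baire space with the countable chain condition. Its dual is $X^*$, and it contains $(X,w)$ as a dense subspace. For a tube $U$, we write $\hU$ for the open subset of $\hX$ given by the same inequalities. For $S\subseteq X^*$, the annihilator $S^\perp$ is always taken in $\hX$. If $S$ is a subspace and $P\subseteq\hX$ is open, then $P+S^\perp$ is $\sigma(\hX,S)$-open, because restriction to $S$ is a coordinate projection for a suitable basis.

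From now on \emph{a.e.} means outside a meagre subset of $\hX$. A \emph{generic function} is a real function which is defined and continuous on a comeagre subset of $\hX$. Two of them are identified if they agree a.e. They form an algebra containing $X^*$. For $\nu\in\hX$ we put
$$ \Delta_\nu w=w(\cdot+\nu)-w. $$
If $N$ is a subspace of $\hX$ and $P=P+N$ is open, we say that $w$ is \emph{$N$-invariant on $P$} when, for each $\nu\in N$, $\Delta_\nu w=0$ a.e. on $P$. We omit $P$ when $P=\hX$.

We also need values at the points of $X$. For $x\in X$ fix an ultrafilter on $\hX$ containing the comeagre sets and the neighbourhoods of $x$, and let $w(x)\in[-\infty,\infty]$ be the limit of $w$ along it. This evaluation is linear and multiplicative on the functions which are a.e. bounded near $x$, and it gives the elements of $X^*$ their usual values.

\begin{fact}\label{generic}
Let $w$ be a generic function and let $P\subseteq\hX$ be open.
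\begin{itemize}
\item[(a)] $|w|\leq m$ a.e. on $P$ if and only if $|w(x)|\leq m$ for all $x\in P\cap X$.
\item[(b)] If $w$ is $N$-invariant on $P+N$ and $|w|\leq m$ a.e. on $P$, then $|w|\leq m$ a.e. on $P+N$.
\item[(c)] If $\Delta_\nu w$ does not vanish a.e. on $P$, there are $\eps>0$, a nonempty open set $P'\subseteq P$ and a neighbourhood $Q$ of $\nu$ such that, for each $\nu'\in Q$, $|\Delta_{\nu'}w|>\eps$ a.e. on $P'$.
\end{itemize}
\end{fact}

\noindent
{\bf Proof.} Let $D$ be a comeagre set on which $w$ is continuous. If $|w|\leq m$ does not hold a.e. on an open set, then $|w|>m+\eps$ a.e. on a nonempty open subset of it, for some $\eps>0$. In $(a)$ this subset meets $X$, and in $(b)$ it meets a translate $P+\nu$ with $\nu\in N$. Both statements follow. For $(c)$ choose $\xi\in P\cap D$ with $\xi+\nu\in D$ and $w(\xi+\nu)\neq w(\xi)$, and use the continuity of $w|_D$ at these two points.\findemo\\

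A weakly continuous function $u:X\to\R$ has a finite limit at all points of a $G_\delta$ subset of $\hX$ containing $X$. These limits define a generic function $\hu$, which depends linearly on $u$ and satisfies $\hu(x)=u(x)$ for $x\in X$. The next lemma is the usual factorization argument for dense subspaces of products, see \cite{Arh}.

\begin{lema}\label{support}
If $u$ is $\sigma(X,F)$-continuous, there is a subspace $S\subseteq F$ of countable dimension such that $\hu$ is $S^\perp$-invariant.
\end{lema}

\noindent
{\bf Proof.} For $j\in\N$ consider the basic $\sigma(\hX,F)$-open sets on whose trace $u$ has oscillation less than $1/j$. They cover $X$, so countably many of them have a dense union $D_j$. Let $S$ be spanned by the functionals that define all the chosen sets. If $\xi\in\bigcap_jD_j$ and $\nu\in S^\perp$, then for every $j$ the points $\xi$ and $\xi+\nu$ lie together in one of the sets chosen for $j$. Hence $\hu(\xi+\nu)=\hu(\xi)$.\findemo\\

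Let $Z$ be a separable closed subspace of $G$. A subspace $S\subseteq X^*$ of countable dimension is \emph{adapted} to $Z$ if it contains the functionals defining $O$, and $\hu_g$ is $S^\perp$-invariant for all $g$ in a dense subset of $Z$. Adapted subspaces exist by Lemma \ref{support}. Given one, we put $N=S^\perp$ and
$$ N_g=\{\nu\in N:\mbox{for each } t\in\R,\ \Delta_{t\nu}\hu_g=0 \mbox{ a.e. on } \hO\}\qquad(g\in Z). $$
As $\hO+N=\hO$, this is a linear subspace of $N$. It is closed by Fact \ref{generic}$(c)$.

\begin{lema}\label{codim}
For every $g\in Z$, the codimension of $N_g$ in $N$ is at most $n$.
\end{lema}

\noindent
{\bf Proof.} Let $L\subseteq N$ be a subspace of dimension $n+1$, and give it a norm. Direct the pairs $\lambda=(A,k)$, where $A\subseteq O$ is finite and $k\in\N$, in the natural way. Choose $g_\lambda\in Z$ such that $\hu_{g_\lambda}$ is $N$-invariant and $k\|g-g_\lambda\|<\eta(A)$. Lemma \ref{tubes} gives a set $\Phi_\lambda$ of at most $n$ functionals with $A\subseteq O(\Phi_\lambda)$ and $|u_{g-g_\lambda}|\leq n/k$ on $O(\Phi_\lambda)$. Take a unit vector $\nu_\lambda\in L\cap\Phi_\lambda^\perp$. For every $t\in\R$,
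\begin{equation}\label{small}
|\Delta_{t\nu_\lambda}\hu_g|=|\Delta_{t\nu_\lambda}\hu_{g-g_\lambda}|\leq 2n/k\quad\mbox{a.e. on } \hO(\Phi_\lambda).
\end{equation}
Let $\nu\in L$ be a cluster point of $(\nu_\lambda)$. It is nonzero, so it suffices to show that $\nu\in N_g$.

Suppose that $\Delta_{t\nu}\hu_g$ does not vanish a.e. on $\hO$. Take $\eps$, $P'\subseteq\hO$ and $Q\ni t\nu$ from Fact \ref{generic}$(c)$, and pick $x\in P'\cap X$. There is $\lambda=(A,k)$ with $x\in A$, $2n/k<\eps$ and $t\nu_\lambda\in Q$. Then (\ref{small}) fails a.e. on the nonempty open set $P'\cap\hO(\Phi_\lambda)$, a contradiction.\findemo\\

The next lemma is the central step. It says that the functions $\hu_g$ are affine in the directions of $N$, with slopes in one finite-dimensional space.

\begin{lema}\label{affine}
There is a finite-dimensional space $\mathcal C$ of generic functions restricted to $\hO$ with the following properties.
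\begin{itemize}
\item[(a)] Every separable closed $Z\subseteq G$ has an adapted subspace $S$ such that, for each $g\in Z$, the formula $L_g\nu=(\Delta_\nu\hu_g)|_{\hO}$ defines a linear map $L_g:S^\perp\to\mathcal C$ with closed kernel.
\item[(b)] $\mathcal C$ is spanned by restrictions of functions of the form $\Delta_\nu\hu_g$ which are a.e. bounded near $0$.
\end{itemize}
\end{lema}

\noindent
{\bf Proof.} Fix $Z$. For an adapted $S$ let $r(S)\leq n$ be the largest codimension of $N_g$ in $N$, for $g\in Z$. Enlarging $S$ cannot increase this number. Call $S$ \emph{optimal} if $r(S)$ has the least possible value $r$, and fix an optimal $S$. Every closed subspace of finite codimension in $N$ is the annihilator of a larger adapted subspace. Therefore:
\begin{itemize}
\item[$(\dagger)$] for each closed subspace $N'\subseteq N$ of finite codimension there is $g'\in Z$ such that $N_{g'}\cap N'$ has codimension $r$ in $N'$.
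\end{itemize}
Any such $g'$ satisfies $N_{g'}+N'=N$, because the codimension of $N_{g'}$ in $N$ is at most $r$.

We first show that $\Delta_\nu\hu_g$ is $N$-invariant on $\hO$ for all $g\in Z$ and $\nu\in N$. Apply $(\dagger)$ to $N'=N_g$. Since $N_{g+g'}\cap N_g=N_{g'}\cap N_g$, we get
$$ N_g+N_{g'}=N=N_g+N_{g+g'}. $$
Write $\nu=\nu_1+\nu_2$ with $\nu_1\in N_g$ and $\nu_2\in N_{g'}$. Then, a.e. on $\hO$,
$$ \Delta_\nu\hu_g=\Delta_{\nu_2}\hu_g=\Delta_{\nu_2}\hu_{g+g'}. $$
The middle term is $N_g$-invariant on $\hO$ and the last one is $N_{g+g'}$-invariant on $\hO$. This proves the assertion.

It follows that $L_g$ is additive on $N$, hence linear over the rationals. Fix $\nu\in N$ and $t\in\R$. For almost every $\xi\in\hO$, the points $\xi+t\nu$ and $\xi+q\nu$, $q\in\mathbb Q$, all belong to a set on which $\hu_g$ is continuous, and $\Delta_{q\nu}\hu_g(\xi)=q\Delta_\nu\hu_g(\xi)$ for all $q$. Letting $q\to t$ we obtain $L_g(t\nu)=tL_g\nu$. So $L_g$ is linear, its kernel is $N_g$, and its rank is at most $r$. Clearly $L_g$ also depends linearly on $g$.

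Choose $g_0\in Z$ such that $L_{g_0}$ has rank $r$, and let $\mathcal C_Z$ be its range. Given $g\in Z$, apply $(\dagger)$ to $N'=N_g\cap N_{g_0}$. The maps $L_{g'}$, $L_{g'+g}$ and $L_{g'+g_0}$ coincide on $N'$, where they already have rank $r$. Hence all three have the range $L_{g'}(N')$. By subtraction, this $r$-dimensional space contains the ranges of $L_g$ and $L_{g_0}$. Thus $L_g(N)\subseteq\mathcal C_Z$ for all $g\in Z$.

Any adapted subspace containing $S$ is optimal as well. It produces an $r$-dimensional subspace of $\mathcal C_Z$, hence the same space. So $\mathcal C_Z$ does not depend on the optimal subspace, and $Z\subseteq Z'$ implies $\mathcal C_Z\subseteq\mathcal C_{Z'}$. As all these spaces have dimension at most $n$, there is a largest one, which we call $\mathcal C$. This gives $(a)$.

For $(b)$, note that replacing $\nu$ by a small multiple only rescales $L_g\nu$. Since $u_g$ is bounded on some tube, $\Delta_\nu\hu_g$ is then a.e. bounded near $0$.\findemo\\

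Choose a tube $U_0\subseteq O$ for which the restriction of $\mathcal C$ to $\hU_0$ has the least possible dimension $s\geq0$. Select a basis $c_1,\dots,c_s$ of this restriction among the functions in Lemma \ref{affine}$(b)$, regarded as generic functions on all of $\hX$. After shrinking $U_0$ we have:
\begin{itemize}
\item the $c_j$ are a.e. bounded on $\hU_0$;
\item they are linearly independent on every neighbourhood of $0$;
\item they are $S_1^\perp$-invariant for some subspace $S_1\subseteq F$ of countable dimension, by Lemma \ref{support}.
\end{itemize}

\begin{lema}\label{kernel}
Let $U=O(\Psi)$ be a tube such that the $c_j$ are a.e. bounded on $\hU$.
\begin{itemize}
\item[(a)] If $v$ is $\sigma(X,F)$-continuous, $f_1,\dots,f_s\in X^*$, and $v-\sum_jc_jf_j$ is bounded on $U$, then every $f_j$ belongs to $F+\spn\Psi$.
\item[(b)] The tuples $(f_j)\in(X^*)^s$ for which $\sum_jc_jf_j$ is bounded on $U$ form a finite-dimensional space.
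\end{itemize}
\end{lema}

\noindent
{\bf Proof.} Let $S$ be a subspace of countable dimension with $S_1\subseteq S\subseteq F$ such that $\widehat v$ is $S^\perp$-invariant. The function $w=\widehat v-\sum_jc_jf_j$ is a.e. bounded on $\hU$. For $\nu\in(S\cup\Psi)^\perp$, the functions
$$ \Delta_{t\nu}w=-t\sum_j\nu(f_j)c_j $$
are therefore a.e. bounded on $\hU$, uniformly in $t$. By linear independence, $\nu(f_j)=0$ for all $j$. Hence $f_j\in S+\spn\Psi$, which proves $(a)$.

For $v=0$ we may take $S=S_1$, so the space in $(b)$ has countable dimension. It is complete for the norm $\sum_j\|f_j\|+\sup_U|\sum_jc_jf_j|$, and so its dimension is finite.\findemo

\begin{prop}\label{operators}
There are a tube $U=O(\Psi)\subseteq U_0$, a constant $C$ and operators $A_1,\dots,A_s:G\to X^*$, with ranges in $F+\spn\Psi$, such that
\begin{equation}\label{estimate}
\Big|u_g(x)-\sum_{j=1}^s c_j(x)\,(A_jg)(x)\Big|\leq C\|g\|\qquad(x\in U,\ g\in G).
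\end{equation}
\end{prop}

\noindent
{\bf Proof.} Let $Z\subseteq G$ be separable and closed. Take $S$ from Lemma \ref{affine}$(a)$, enlarged so as to contain $S_1$ and the functionals defining $U_0$. Let $g\in Z$. The coordinates of $(L_g\nu)|_{\hU_0}$ in the basis $(c_j)$ are linear functionals of $\nu\in S^\perp$ which vanish on a closed subspace of finite codimension. So they are continuous, and they have the form $\nu(f_j)$ with $f_j\in X^*$. This means that $\hu_g-\sum_jc_jf_j$ is $S^\perp$-invariant on $\hU_0$. Being a.e. bounded near $0$, this function is a.e. bounded on a $\sigma(\hX,S)$-neighbourhood of $0$, by Fact \ref{generic}$(b)$.

As $S$ has countable dimension, there is a decreasing sequence of tubes $O_m\subseteq U_0$ which is a base of $\sigma(X,S)$-neighbourhoods of $0$. We have shown that the sets
$$ Z_m=\Big\{g\in Z: \Big|u_g-\sum_jc_jf_j\Big|\leq m \mbox{ on } O_m \mbox{ for some } (f_j)\in(mB_{X^*})^s\Big\} $$
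cover $Z$. They are convex and symmetric, and they are closed by weak$^*$ compactness. So one of them contains a ball of $Z$ centred at $0$. Hence the following holds for all sufficiently large $m$:
\begin{itemize}
\item[$(\ddagger)$] there is $\Phi\in(mB_{X^*})^m$ such that each $g\in B_Z$ admits $(f_j)\in(mB_{X^*})^s$ with $|u_g-\sum_jc_jf_j|\leq m$ on $U_0\cap O(\Phi)$.
\end{itemize}

A single $m$ works for all separable $Z$. Otherwise, choose for each $m$ a subspace for which $(\ddagger)$ fails and consider the closed span of all of them. Now take weak$^*$ limits of the tuples $\Phi$ and $(f_j)$ along an ultrafilter on the directed set of separable closed subspaces of $G$ which contains all its tails. A point of the limit tube lies in the tube corresponding to $Z$ for a set of $Z$ in the ultrafilter. Therefore $(\ddagger)$ holds for $Z=G$.

Write the resulting tube as $U=U_0\cap O(\Phi)=O(\Psi)$. Let $\Lambda$ be the space of those $(g,f_1,\dots,f_s)\in G\times(X^*)^s$ for which
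$$ \|g\|+\sum_j\|f_j\|+\sup_U\Big|u_g-\sum_jc_jf_j\Big| $$
is finite. With this norm $\Lambda$ is a Banach space. Its projection to $G$ is onto, and has finite-dimensional kernel by Lemma \ref{kernel}$(b)$. So the projection has a bounded linear right inverse $g\mapsto(g,A_1g,\dots,A_sg)$. This gives (\ref{estimate}), and Lemma \ref{kernel}$(a)$ gives the assertion on the ranges.\findemo\\

\noindent
{\bf Proof of Theorem \ref{local}.} Now $F$ is closed. Write $F+\spn\Psi=F\oplus W$ with $W\subseteq\spn\Psi$. The projections of this sum are bounded, and the unit ball of $W$ is uniformly bounded on $U$. Hence we may discard the $W$-components of the $A_j$, at the cost of increasing $C$, and assume that $A_j(G)\subseteq F$.

The functions $c_j$ and $\hu_g-\sum_jc_jA_jg$ are then $F^\perp$-invariant. By Fact \ref{generic} their bounds extend to $\hU+F^\perp$, which is $\sigma(\hX,F)$-open. So we may assume that (\ref{estimate}) holds on a tube $U=O(\Psi)$ with $\Psi\subseteq F$, and that the $c_j$ are a.e. bounded on $\hU$.

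Since $G$ is norming, we may regard $Y$ as a closed subspace of $G^*$. Define $T_j':X\to G^*$ by $(T_j'x)(g)=(A_jg)(x)$. Then $h(x)-\sum_jc_j(x)T_j'x$ is bounded on $U$. If $\phi\in G^{**}$ vanishes on $Y$, it follows that $\sum_jc_j\,(\phi\circ T_j')$ is bounded on $U$. By Lemma \ref{kernel}, all the functionals $\phi\circ T_j'$ lie in one finite-dimensional subspace of $F$. Let $E\subseteq X$ be the intersection of their kernels. By the Hahn--Banach theorem, $T_j'(E)\subseteq Y$.

Choose a $\sigma$-continuous projection $\pi$ of $X$ onto $E$ and put $T_j=T_j'\pi$. These are $\sigma$-continuous operators into $Y$. After shrinking $U$, the finite rank operator $I-\pi$ is bounded on $U$, and the required estimate follows.

Finally, let $P\subseteq\hU$ be a nonempty $\sigma(\hX,F)$-open set. The $c_j$ are continuous on a common comeagre set. So there is a nonempty open $P'\subseteq P$ on which each $c_j$ is a.e. within $\eps/2$ of a constant. By Fact \ref{generic} the same holds at every point of $X\cap(P'+F^\perp)$, a nonempty $\sigma(X,F)$-open subset of $P\cap X$.\findemo\\

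\noindent
{\bf Proof of Theorem \ref{cp}.} Let $h$ be such a map. Again it suffices to work at $0$. Let $X=C(\beta\Omega)$ be the Banach space of bounded continuous functions on $\Omega$, and let $F$ be the linear span of the evaluations at points of $\Omega$. Apply Proposition \ref{operators} to $h|_X$ and put $W=\spn\Psi$.

We claim that each $A_j$ has finite rank. The set $M_k$ of measures on $\beta\Omega$ supported by at most $k$ points is norm closed, and the closed sets $A_j^{-1}(M_k+kB_W)$ cover $G$. By Baire's theorem, $A_j(G)\subseteq M_{2k}+W$ for some $k$. The finitely supported members of $W$ live on a common finite set. Hence the finitely supported members of $A_j(G)$ form a subspace of finite codimension in which the supports have bounded size. Let $\mu_0$ have the largest support in this subspace. For any other member $\mu$ and all but finitely many $t$, the support of $\mu_0+t\mu$ is the union of the two supports. So $\mu$ is supported by the support of $\mu_0$, and the claim follows.

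Thus there are a tube $U'$ and a constant $C'$ with $|u_g|\leq C'\|g\|$ on $U'$ for all $g\in G$. By Lemma \ref{support} and Fact \ref{generic}, this extends to the $\sigma(X,F)$-neighbourhood $X\cap(\widehat{U'}+F^\perp)$ of $0$. Since $X$ is dense in $C_p(\Omega)$, it extends further to a neighbourhood of $0$ in $C_p(\Omega)$. As $G$ is norming, $h$ is bounded there. The last assertion of the theorem holds because nonempty $\sigma(Y,G)$-open sets are unbounded when $Y$ is infinite-dimensional.\findemo

\section{Homeomorphisms}

Throughout this section $F$ and $G$ are norm closed and norming. In particular, the $\sigma$-continuous operators on $X$ form a Banach algebra. We need a version of the Neumann series which ignores finitely many dimensions.

\begin{lema}\label{fredholm}
Let $D$ be a $\sigma$-continuous operator on $X$ such that $\|De\|\leq\|e\|/2$ for all $e$ in a $\sigma(X,F)$-closed subspace $E$ of finite codimension. Then $I-D$ is invertible in the algebra of $\sigma$-continuous operators modulo those of finite rank.
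\end{lema}

\noindent
{\bf Proof.} Let $d$ be the codimension of $E$. The subspace $E_k=\bigcap_{0\leq i<k}D^{-i}(E)$ is $\sigma(X,F)$-closed and has codimension at most $kd$, and $\|D^k|_{E_k}\|\leq2^{-k}$. Lifting an Auerbach basis of $X/E_k$, we obtain a $\sigma$-continuous projection $\pi_k$ onto $E_k$ with $\|\pi_k\|\leq1+2kd$. For large $k$ we have $\|D^k\pi_k\|<1$, so $I-D^k\pi_k$ is invertible. Up to a finite rank operator it equals $I-D^k=(I-D)(I+D+\dots+D^{k-1})$, and these two factors commute.\findemo\\

The second lemma controls the remaining dimensions. Its statement refers to the products of a weak topology with the usual topologies of $\R^a$ and $\R^b$.

\begin{lema}\label{degree}
Let $E$ be a Banach space with the topology $\sigma(E,H)$, where $H\subseteq E^*$ is a subspace that separates points. Let $h=(h_1,h_2):E\times\R^a\to E\times\R^b$ be a homeomorphism with $h(0)=0$. Suppose that, for some $C>0$,
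\begin{equation}\label{near}
\|h_1(e,s)-e\|\leq\tfrac19\|e\|+C
\end{equation}
for all $(e,s)$ in a neighbourhood of $0$. Then $a\geq b$.
\end{lema}

\noindent
{\bf Proof.} Suppose that $a<b$. Choose a basic neighbourhood $U$ of $0$ on which (\ref{near}) holds and $|h_2|<1$. Then choose a basic neighbourhood $V$ of $0$ with $h^{-1}(V)\subseteq U$. Let $E_0$ be the common kernel of the finitely many functionals of $H$ used to define $U$ and $V$. Let $\rho:E\to L=E/E_0$ be the quotient map, where $L$ has the quotient norm. Whether a pair $(e,s)$ belongs to $U$, or to $V$, depends only on $(\rho e,s)$.

There is a norm continuous map $\beta:L\to E$ with $\rho\beta w=w$ and $\|\beta w\|\leq2\|w\|$. This is the Bartle--Graves theorem, which here only requires a partition of unity on the unit sphere of $L$. Put $R=10C$ and
$$ K=\{(w,t)\in L\times\R^b:\|w\|\leq R,\ |t|\leq1\}. $$
For $(w,t)\in K$ and $\tau\in[0,1]$ define
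$$ (e,s)=h^{-1}(\beta w,t),\qquad e_\tau=(1-\tau)e+\tau\beta\rho e, $$
$$ \Gamma_\tau(w,t)=\big(\rho h_1(e_\tau,s),\,h_2(e_\tau,s)\big). $$
As $\rho$ is $\sigma(E,H)$-continuous, $\Gamma$ is a continuous homotopy of maps from $K$ to $L\times\R^b$. The map $\Gamma_0$ is the identity. Note that $\rho e_\tau=\rho e$ and $\|e_\tau\|\leq2\|e\|$.

We claim that no $\Gamma_\tau$ vanishes on the boundary of $K$. Suppose that $\Gamma_\tau(w,t)=0$. Then $h(e_\tau,s)\in V$, so $(e_\tau,s)\in U$, and hence $(e,s)\in U$. In particular $|t|=|h_2(e,s)|<1$. By (\ref{near}),
$$ \|\beta w-e\|\leq\tfrac19\|e\|+C,\qquad\mbox{so that}\qquad\|e\|\leq\tfrac98(2R+C). $$
Using (\ref{near}) again, together with $\rho h_1(e_\tau,s)=0$, we get
\begin{align*}
\|w\|&\leq\|\rho(\beta w-e)\|+\|\rho(e_\tau-h_1(e_\tau,s))\|\\
&\leq\tfrac13\|e\|+2C\leq\tfrac34R+\tfrac{19}8C<R.
\end{align*}
This proves the claim.

Therefore $\Gamma_1$ has Brouwer degree $1$ at $0$. Consequently, the range of every continuous map uniformly close enough to $\Gamma_1$ contains a neighbourhood of $0$. On the other hand $\Gamma_1=\psi\circ\alpha$, where $\alpha(w,t)=(\rho e,s)$ takes values in $L\times\R^a$, and
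$$ \psi(w',s)=\big(\rho h_1(\beta w',s),\,h_2(\beta w',s)\big). $$
Approximate $\psi$ uniformly on the compact set $\alpha(K)$ by a smooth map $\psi'$. Since $a<b$, the range of $\psi'\circ\alpha$ has Lebesgue measure zero in $L\times\R^b$. This is a contradiction.\findemo\\

\noindent
{\bf Proof of Theorem \ref{main}.} Only $(i)\Rightarrow(ii)$ needs a proof. Let $h:X\to Y$ be a homeomorphism. All topological terms below refer to $\sigma(X,F)$ and $\sigma(Y,G)$.

Apply Theorem \ref{local} to $h$ at some point and to $h^{-1}$ at its image. After shrinking the two neighbourhoods, we obtain nonempty open sets $U$ and $V=h(U)$, and $\sigma$-continuous operators $T_x:X\to Y$ and $S_y:Y\to X$, such that $h(x)-T_xx$ is bounded on $U$ and $h^{-1}(y)-S_yy$ is bounded on $V$. The norms of all these operators are bounded by some $M\geq1$. Put $\eps=1/(20M)$.

By the last assertion of Theorem \ref{local}, we can shrink $U$ so that all the $T_x$ are within $\eps$ of one of them, say $T$. We can then shrink $V$, keeping $V=h(U)$, so that all the $S_y$ are within $\eps$ of one of them, say $S$. After translations in $X$ and $Y$, we have $0\in U$, $h(0)=0$ and, for some constant $C$,
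\begin{equation}\label{both}
\begin{aligned}
\|h(x)-Tx\|&\leq\eps\|x\|+C &&(x\in U),\\
\|h^{-1}(y)-Sy\|&\leq\eps\|y\|+C &&(y\in V).
\end{aligned}
\end{equation}

The set $U$ contains a closed subspace $E$ of finite codimension. For $e\in E$, the inequalities (\ref{both}) give
$$ \|e-STe\|\leq\|e-Sh(e)\|+M\|h(e)-Te\|\leq\eps(2M+\eps)\|e\|+C_1, $$
with $C_1$ independent of $e$. Replacing $e$ by $te$ and letting $t\to\infty$, we find that $\|e-STe\|\leq\|e\|/2$. In particular,
\begin{equation}\label{below}
\|e\|\leq2M\|Te\|\qquad(e\in E).
\end{equation}
In the same way, $\|y-TSy\|\leq\|y\|/2$ on a closed subspace of finite codimension in $Y$.

By Lemma \ref{fredholm}, applied to $I-ST$ and to $I-TS$, there are $\sigma$-continuous operators $S',S'':Y\to X$ such that $S'T-I$ and $TS''-I$ have finite rank. Replace $E$ by $E\cap\ker(S'T-I)$. Then $T|_E$ is a linear homeomorphism onto
$$ T(E)=\{y\in Y:S'y\in E,\ TS'y=y\}, $$
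which is closed. It has finite codimension, because $T(X)\supseteq\ker(TS''-I)$. Hence we have topological direct sums $X=E\oplus X_1$ and $Y=T(E)\oplus Y_1$, where $a=\dim X_1$ and $b=\dim Y_1$ are finite. It remains to prove that $a=b$.

For $e\in E$ and $s\in X_1$ write $h(e+s)=Th_1(e,s)+h_2(e,s)$, with $h_1(e,s)\in E$ and $h_2(e,s)\in Y_1$. Then $(h_1,h_2)$ is a homeomorphism of $E\times X_1$ onto $E\times Y_1$ which fixes $0$. On a neighbourhood of $0$ both $s$ and $h_2(e,s)$ are bounded. There (\ref{both}) and (\ref{below}) give
$$ \|h_1(e,s)-e\|\leq2M\|Th_1(e,s)-Te\|\leq2M\eps\|e\|+C_2=\tfrac1{10}\|e\|+C_2. $$
It follows that also $\|h_1(e,s)-e\|\leq\frac19\|h_1(e,s)\|+\frac{10}9C_2$. So Lemma \ref{degree} applies both to $(h_1,h_2)$ and to its inverse, and $a=b$.

Extend $T|_E$ by any linear bijection of $X_1$ onto $Y_1$. The result is an isomorphism of $X$ onto $Y$ which is $\sigma$-continuous and has a $\sigma$-continuous inverse. Its adjoint therefore maps $G$ onto $F$.\findemo\\

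\noindent
{\bf Proof of Corollaries \ref{weak} and \ref{renorm}.} An isomorphism is a weak homeomorphism, and its adjoint is a weak$^*$ homeomorphism. Conversely, if $(X,w)$ and $(Y,w)$ are homeomorphic, apply Theorem \ref{main} with $F=X^*$ and $G=Y^*$. If $(X^*,w^*)$ and $(Y^*,w^*)$ are homeomorphic, apply it to the dual spaces with the norming subspaces $X\subseteq X^{**}$ and $Y\subseteq Y^{**}$. The adjoint of the resulting isomorphism maps $Y$ onto $X$. Finally, an isomorphism as in Theorem \ref{main}$(ii)$ transports equivalent norms and preserves each of the properties listed in Corollary \ref{renorm}.\findemo

\end{document}
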